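\documentclass[fleqn,reqno,11pt,a4paper]{amsart}
\usepackage[a4paper,margin=33mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\defect}{def}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\restrict}{\mathbin{\llcorner}}
\newcommand{\proofstep}[1]{\medskip\noindent\textit{#1}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{On a pointwise form of Cheeger's conjecture}
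\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a Lipschitz map from a separable metric space to $\R^d$ and let $N\subset\R^d$ be Lebesgue null. We construct countably many Lipschitz functions which have no common point of differentiability with respect to $\phi$ in $\phi^{-1}(N)$. Where $\phi$ is uniformly non-degenerate, $d$ functions suffice, and this number is optimal. This removes the measure from the theorem of De Philippis, Marchese and Rindler that settled Cheeger's conjecture. The construction also extends Zahorski's theorem to every dimension: the non-differentiability sets of Lipschitz maps $\R^d\to\R^d$ are exactly the Lebesgue null $G_{\delta\sigma}$-sets.

\vspace{4pt}
\noindent\textsc{Keywords:} Cheeger's conjecture, Lipschitz differentiability space, converse of Rademacher's theorem, Zahorski's theorem.
\end{abstract}

\maketitle

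\section{Introduction}

Cheeger's extension of Rademacher's theorem to metric measure spaces~\cite{Che99} rests on the following notion. Let $(X,\rho)$ be a metric space and let $\phi\colon X\to\R^d$ be Lipschitz. A map $f\colon X\to\R^m$ is \emph{differentiable with respect to $\phi$} at $x$ if there is exactly one matrix $A\in\R^{m\times d}$ such that
\[
\Lip(f-A\phi)(x)=0,\qquad\text{where}\qquad
\Lip g(x):=\limsup_{y\to x}\frac{|g(y)-g(x)|}{\rho(x,y)}.
\]
A metric measure space $(X,\rho,\mu)$ is a \emph{Lipschitz differentiability space}, see~\cite{Kei04,Bat15}, if it is covered by countably many \emph{charts} $(U,\phi)$, on each of which every real-valued Lipschitz function is $\mu$-almost everywhere differentiable.

Cheeger conjectured that the image of a chart of positive measure cannot be Lebesgue null~\cite[Conjecture~4.63]{Che99}. De Philippis, Marchese \& Rindler~\cite{DMR17} confirmed this by combining results from~\cite{Bat15,AM16,DR16}. They showed that every chart satisfies
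\begin{equation}\label{eq:DMR}
\phi_\#(\mu\restrict U)\ll\Lcal^d .
\end{equation}
Since then, Bate \& Weigt~\cite{BW25} have quantified the underlying PDE argument and used it to prove that $d$-dimensional charts of finite $\mathcal H^d$-measure are rectifiable. Eriksson-Bique \& Murugan~\cite{EM25} have obtained analogues of~\eqref{eq:DMR} for Dirichlet forms and Sobolev maps. These results concern a given measure and give no information on the sets that it neglects.

For $X=\R^d$ and $\phi=\Id$ the difference between measures and sets is that between the weak and the strong converse of Rademacher's theorem. The weak converse is~\eqref{eq:DMR}. The strong one says that every Lebesgue null set is \emph{contained} in the non-differentiability set of a Lipschitz map $\R^d\to\R^d$. It is due to Alberti, Cs\"ornyei \& Preiss for $d=2$, see~\cite{ACP05,ACP10}. The case $d\ge3$ was announced by Cs\"ornyei \& Jones~\cite{Jon11}, but to our knowledge their proof has not appeared. On the line more is known: Zahorski~\cite{Zah46} proved that the non-differentiability sets of Lipschitz functions are \emph{exactly} the null $G_{\delta\sigma}$-sets. In higher dimensions, Maleva \& Preiss~\cite{MP19} showed that countable unions of cone unrectifiable $F_\sigma$-sets are exact non-differentiability sets, even of real-valued functions. We know of no earlier characterization for any $d\geq2$.

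Here we prove a strong form of Cheeger's conjecture, which involves no measure on $X$ and has no exceptional points. We quantify the non-degeneracy of $\phi$ by
\[
\sigma_\phi(x):=\min_{\lambda\in\mathbb S^{d-1}}\Lip(\lambda\cdot\phi)(x).
\]
If $\sigma_\phi(x)=0$, then the uniqueness requirement fails and no function is differentiable at $x$, cf.~\cite{BS13}.

\begin{theorem}\label{thm:main}
Let $(X,\rho)$ be a separable metric space, let $\phi\colon X\to\R^d$ be $1$-Lipschitz, and let $N\subset\R^d$ be Lebesgue null. For every $s>0$ there is a $2$-Lipschitz map $f\colon X\to\R^d$ such that
\[
\inf_{A\in\R^{d\times d}}\Lip(f-A\phi)(x)\ge\frac{s}{28d}
\qquad\text{for every $x\in\phi^{-1}(N)$ with $\sigma_\phi(x)>s$.}
\]
In particular, there is a countable family of real-valued Lipschitz functions on $X$ with no common point of differentiability with respect to $\phi$ in $\phi^{-1}(N)$.
\end{theorem}

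The normalization of $\phi$ does not affect differentiability. In a chart of a Lipschitz differentiability space, $\mu$-almost every point is a common point of differentiability of the countable family. Hence $\mu(U\cap\phi^{-1}(N))=0$, which is~\eqref{eq:DMR}. But the theorem needs much less than differentiability almost everywhere: for an arbitrary set $U\subset X$, the image $\phi(U)$ has positive outer measure as soon as each countable family of Lipschitz functions has \emph{one} common point of differentiability in $U$.

In Euclidean space our construction also controls $f$ outside the null set. This extends Zahorski's characterization to all dimensions.

\begin{theorem}\label{thm:Zahorski}
Let $m\ge d\ge1$. A set $E\subset\R^d$ is the set of all non-differentiability points of some Lipschitz map $f\colon\R^d\to\R^m$ if and only if $E$ is a $G_{\delta\sigma}$-set and $\Lcal^d(E)=0$.
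\end{theorem}

The dimension of the target is optimal in both theorems. Indeed, Preiss \& Speight~\cite{PS15} found, for $d\ge2$, a null set that contains a differentiability point of every Lipschitz map $\R^d\to\R^{d-1}$, and this set lies in a null $G_\delta$-set. We do not know whether in general a single map into $\R^d$ can be made non-differentiable on all of $\phi^{-1}(N)$, regardless of the size of $\sigma_\phi$.

Each of the two theorems contains the strong converse of Rademacher's theorem. Note that Theorem~\ref{thm:main} cannot be obtained from that converse by composing with $\phi$. Given any Lipschitz map $g$ on $\R^d$ and any point $x$, choose $t_k\downarrow0$ along which the difference quotients of $g$ at $x$ converge in all coordinate directions. Then the restriction of $g$ to $X=\{x\}\cup\{x+t_ke_i\}_{k,i}$ is differentiable at $x$ with respect to the inclusion.

The proofs use neither Alberti representations nor~\cite{DR16}. They start from the fact that a set of small measure admits a uniformly small vector field $V$ with $0\le DV\le I$ whose divergence is at least $1$ on the set (Proposition~\ref{prop:field}). This fact is implicit in G\'asp\'ar's recent solution of Laczkovich's problem~\cite{Gas26}; we give a different proof. Two further ingredients are needed. The first is a rule for adding up such fields so that the derivatives stay bounded but cannot converge, although we have no control over the directions in which $DV$ acts (Lemma~\ref{lem:matrix}). The second is a version of $V$ that is differentiable everywhere (Proposition~\ref{prop:W}). The general scheme, in which perturbations are localized by partitions of unity and kept too small to disturb the earlier scales, goes back to Alberti, Cs\"ornyei \& Preiss; see also~\cite[Section~2]{MP19}.

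\section{Setup}

\subsection{Differentiability with respect to a chart}
Balls are open, $B_R:=B(0,R)\subset\R^d$, and $\omega_d:=\Lcal^d(B_1)$. We write $\LIP(g)$ for the Lipschitz constant of $g$ and set $\Lip g(x):=0$ at isolated points. On a normed space one has $\LIP(g)=\sup_x\Lip g(x)$, as is seen by restricting $g$ to segments. The \emph{differentiability defect} of a Lipschitz map $f\colon X\to\R^m$ at $x$ is
\[
\defect_\phi(f,x):=\inf_{A\in\R^{m\times d}}\Lip(f-A\phi)(x).
\]
It is a seminorm in $f$, it is at most $\LIP(f)$, and it vanishes if all components of $f$ are differentiable at $x$. For $X=\R^d$ and $\phi=\Id$ we omit the subscript. In this case the infimum is attained, so $\defect(f,x)=0$ if and only if $f$ is differentiable at $x$.

\subsection{Sequences of contractions}
Let $\|\cdot\|$ denote the operator norm and set
\[
\Bcal:=\{A\in\R^{d\times d}:\|A\|\le1\},\qquad
\Pcal:=\{P\in\R^{d\times d}:P=P^T,\ 0\le P\le I\}.
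\]
Both sets are compact and convex, and $\|P\|\le\tr P\le d\|P\|$ for $P\in\Pcal$. For an orthogonal matrix $Q\in O(d)$ define
\[
M_Q(A):=-\tfrac12\bigl(A+(I-AA^T)Q\bigr),\qquad A\in\Bcal .
\]
Then $M_Q(A)\in\Bcal$, and $M_Q(A)$ is $\frac32$-Lipschitz in $A$ and $\frac12$-Lipschitz in $Q$. We fix once and for all a sequence $(Q_k)_{k\ge0}$ in $O(d)$ that has every element of $O(d)$ as a cluster point.

\begin{lemma}\label{lem:matrix}
The following assertions hold:
\begin{enumerate}[(i)]
\item If $A\in\Bcal$, $Q\in O(d)$ and $P\in\Pcal$, then $A+M_Q(A)P\in\Bcal$.
\item Let $A_0\in\Bcal$ and $A_{k+1}=A_k+M_{Q_k}(A_k)P_k$, where $P_k\in\Pcal$ and $\tr P_k\ge\frac12$ for all $k$. Then
\[
\limsup_{k\to\infty}\|A_k-A\|\ge\frac1{14d}\qquad\text{for every $A\in\R^{d\times d}$.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v\in\R^d$, $z:=\frac12Pv$ and $w:=v-z$. Since $P^2\le P$, we have $v\cdot z\ge2|z|^2$, and hence $|w|^2\le|v|^2-3|z|^2$. The matrix $H:=I-A^TA$ lies in $\Pcal$, so
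\[
|Hw|^2\le Hw\cdot w=|w|^2-|Aw|^2 .
\]
Using $(I-AA^T)A=AH$ we get
\begin{align*}
|(A+M_Q(A)P)v|^2&=|Aw-(I-AA^T)Qz|^2\\
&\le|Aw|^2-2\,AHw\cdot Qz+|z|^2\\
&\le|Aw|^2+|Hw|^2+2|z|^2\le|w|^2+2|z|^2\le|v|^2 .
\end{align*}

(ii) By (i) the sequence stays in $\Bcal$. Let $\ell$ be the diameter of its set of cluster points; it suffices to show that $\ell\ge1/(7d)$. We may assume $\ell<\frac13$. Take a cluster point $A'$ and a polar decomposition $A'=TQ$ with $T\in\Pcal$ and $Q\in O(d)$. Then
\[
M_Q(A')=-\tfrac12(I+T-T^2)Q,
\]
so $|M_Q(A')v|\ge\frac12|v|$ for all $v$. Consequently,
\[
\|A_{k+1}-A_k\|\ge\tfrac12\bigl(1-3\|A_k-A'\|-\|Q_k-Q\|\bigr)\|P_k\| .
\]
Here $\|P_k\|\ge1/(2d)$, and the upper limits of $\|A_{k+1}-A_k\|$ and $\|A_k-A'\|$ are at most $\ell$. Passing to a subsequence with $Q_k\to Q$ gives $\ell\ge(1-3\ell)/(4d)$. Thus $\ell\ge1/(4d+3)\ge1/(7d)$.
\end{proof}

\subsection{Admissible vector fields}
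We call a Lipschitz map $V\colon\R^d\to\R^d$ \emph{admissible} if $DV\in\Pcal$ almost everywhere. Such a field is $1$-Lipschitz and satisfies $\|DV\|\le\diverg V\le d$ almost everywhere.

\begin{proposition}\label{prop:field}
For every open set $G\subset\R^d$ of finite measure there is an admissible field $V$ with
\[
\|V\|_\infty\le\bigl(\Lcal^d(G)/\omega_d\bigr)^{1/d}
\qquad\text{and}\qquad
\diverg V\ge1\quad\text{a.e.\ in $G$.}
\]
\end{proposition}

This can be derived from G\'asp\'ar's covering theorem for generalized strips~\cite[Lemma~2.5 and Proposition~3.1]{Gas26} by taking limits of fields of the form $\Id-\operatorname{prox}_f$. The argument there uses Brouwer's fixed point theorem. Ours uses an obstacle problem and two classical devices: convex envelopes preserve semiconcavity (see for instance~\cite{KK01}), and a convex function is controlled by the measure of its gradient image, as in Alexandrov's maximum principle.

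\begin{proof}
We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Let $v\le b$ be functions on $\R^d$, with $v$ convex and $b$ continuous. Suppose that $v(x)<b(x)$ and that $v$ has a second-order expansion at $x$ with positive definite Hessian. Then for each neighbourhood $O$ of $x$ there is a convex $\tilde v\le b$ with $\tilde v(x)>v(x)$ and $\tilde v=v$ outside $O$.
\end{itemize}
Indeed, let $l$ be the affine function tangent to $v$ at $x$. Choose a small ball in $O$ centred at $x$, and then $\eps>0$, so that $l+\eps<b$ on the ball and $l+\eps<v$ on its boundary. By convexity $l+\eps<v$ outside the ball, so $\tilde v:=\max\{v,l+\eps\}$ is as required.

\proofstep{Step 1. An obstacle problem.}
Fix $R>0$ and set
\begin{gather*}
G_R:=\{x\in B_R:\dist(x,\R^d\setminus G)>1/R\},\\
q(x):=\tfrac12|x|^2,\qquad h(x):=\tfrac12(|x|-R)_+^2 .
\end{gather*}
Both $h$ and $q-h$ are convex and of class $C^1$. Let $\Fcal$ be the family of convex functions $v\colon\R^d\to\R$ such that $v\le h$ and $v-q/d$ is subharmonic in $G_R$. The function $\max\{q-h,h\}-R^2$ belongs to $\Fcal$, because $q-2h\le R^2$ and because it equals $q-R^2$ in $B_R$. Therefore $u:=\sup\Fcal$ is convex, hence continuous, and
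\[
h-R^2\le u\le h .
\]
The sub-mean value inequality passes to the supremum, so $u\in\Fcal$.

\proofstep{Step 2. Regularity.}
Let $F:=q-u$ and let
\[
F^c(x):=\inf\Bigl\{\sum_it_iF(x_i):t_i\ge0,\ \sum_it_i=1,\ \sum_it_ix_i=x\Bigr\}
\]
be its convex envelope. Since $q-h\le F^c\le F$, the function $w:=q-F^c$ satisfies $u\le w\le h$. The convexity of $u$ gives
\[
F(x+z)+F(x-z)\le2F(x)+|z|^2\qquad\text{for all $x,z\in\R^d$.}
\]
Translating the points $x_i$ by $\pm z$, we see that $F^c$ satisfies the same inequality. Hence $w$ is convex. As $q-w$ is convex too, $w$ is of class $C^{1,1}$ and $D^2w\in\Pcal$ almost everywhere.

Let $x\in G_R$ be a point at which $w$ is twice differentiable. If $w(x)>u(x)$, then $F^c(x)<F(x)$. Since $F^c$ is the largest convex minorant of $F$, $(*)$ shows that $I-D^2w(x)$ is not positive definite, and so $\Delta w(x)\ge1$. If $w(x)=u(x)$, then for small $t$ the mean of $w$ over $\partial B(x,t)$ is at least that of $u$, which is at least $w(x)+t^2/(2d)$. Again $\Delta w(x)\ge1$. It follows that $w\in\Fcal$, and thus $w=u$. We have shown that $\nabla u$ is admissible and that $\Delta u\ge1$ almost everywhere in $G_R$.

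\proofstep{Step 3. The gradient bound.}
The closure of $G_R$ lies in $G$. So $(*)$ and the maximality of $u$ imply that $\det D^2u=0$ almost everywhere in $\{u<h\}\setminus G$. Since $0\le\det D^2u\le1$, the area formula gives
\[
\Lcal^d\bigl(\nabla u(\{u<h\})\bigr)\le\Lcal^d(G).
\]
Let $r>(\Lcal^d(G)/\omega_d)^{1/d}$. The map $\nabla u$ is onto, because $u$ grows superlinearly. Hence there is a point $z$ with $|\nabla u(z)|<r$ and $u(z)=h(z)$. At this point $\nabla h(z)=\nabla u(z)$, so $|z|<R+r$. By convexity,
\[
u(x)\ge h(z)+\nabla u(z)\cdot(x-z)\ge-r(|x|+R+r)\qquad\text{for all $x$.}
\]
As $u$ is convex and $u\le0$ in $B_R$, we obtain
\[
|\nabla u(x)|\le\frac{-u(x)}{R-|x|}\le r\,\frac{R+|x|+r}{R-|x|}\qquad\text{for $x\in B_R$.}
\]
Now let $R\to\infty$. Along a subsequence the fields $\nabla u$ converge locally uniformly to a field $V$, and their derivatives converge weakly* in $L^\infty$. Thus $V$ is admissible, $\diverg V\ge1$ almost everywhere in $G=\bigcup_RG_R$, and $|V|\le r$ for every $r$ as above.
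\end{proof}

In order to differentiate a series of admissible fields at every point, we need to control the maximal difference quotient
\[
V^*(x):=\sup_{z\ne0}\frac{|V(x+z)-V(x)|}{|z|}.
\]
This is a lower semicontinuous function of $x$. The iteration in the next proof is modelled on Rubio de Francia's construction of $A_1$-weights~\cite{RdF84}.

\begin{lemma}\label{lem:A1}
For every $\eps>0$ there is $\beta(\eps)>0$ with the following property. If $K\subset\R^d$ is compact and $\Lcal^d(K)<\beta(\eps)$, then there is a smooth admissible field $V$ with bounded second derivatives such that
\[
\|V\|_\infty\le\eps,\qquad
\diverg V\ge\tfrac12\ \text{ on $K$},\qquad
V^*\le2\diverg V+\eps\ \text{ on $B_1$.}
\]
\end{lemma}

\begin{proof}
Below, $C$ denotes constants that depend only on $d$.

\proofstep{Step 1.}
We claim that every admissible field $V$ with $\|V\|_\infty\le\eps/4$ satisfies
\begin{equation}\label{eq:weak}
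\Lcal^d\bigl(\{x\in B_2:V^*(x)>\eps/2\}\bigr)\le C\eps^{-d-1}\|V\|_\infty .
\end{equation}
If $x$ belongs to this set, there is $z$ with $|V(x+z)-V(x)|>\eps|z|/2$, and necessarily $r:=|z|<1$. Morrey's inequality and the bound $\|DV\|^{d+1}\le\diverg V$ yield
\[
\eps^{d+1}\le\frac{C}{r^d}\int_{B(x,r)}\diverg V\,dy .
\]
So the Hardy--Littlewood maximal function of $\mathbf 1_{B_3}\diverg V$ is at least $\eps^{d+1}/C$ at $x$. Moreover, $\diverg V\ge0$, and $\int_{B_3}\diverg V\,dy\le C\|V\|_\infty$ by the divergence theorem. The weak $(1,1)$ inequality now gives~\eqref{eq:weak}.

\proofstep{Step 2.}
Fix an integer $L\geq1$ with $2^{-L}\le\eps/2$, and let $G_1\supset K$ be open with $\Lcal^d(G_1)<\beta(\eps)$. For $n=1,\dots,L$ let $V_n$ be the field that Proposition~\ref{prop:field} provides for $G_n$, and define the open set
\[
G_{n+1}:=\{x\in B_2:V_n^*(x)>\eps/2\}.
\]
If $\beta(\eps)$ is small enough in terms of $\eps$ and $d$, then repeated use of~\eqref{eq:weak} shows that $\|V_n\|_\infty\le\eps/4$ for all $n\le L$. Since $V_n^*\le1$, we have
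\[
V_n^*\le\eps/2+\mathbf 1_{G_{n+1}}\le\eps/2+\diverg V_{n+1}
\qquad\text{a.e.\ in $B_2$, for $n<L$.}
\]
The field $\tilde V:=\sum_{n=1}^L2^{-n}V_n$ is admissible and bounded by $\eps$. It satisfies $\diverg\tilde V\ge\frac12$ almost everywhere in $G_1$, and
\[
\tilde V^*\le\eps/2+2\diverg\tilde V+2^{-L}\le2\diverg\tilde V+\eps\qquad\text{a.e.\ in $B_2$.}
\]
Let $\kappa$ be a standard mollifier of radius less than $\min\{1,\dist(K,\R^d\setminus G_1)\}$. Then $V:=\tilde V*\kappa$ has all the required properties, because $V^*\le\tilde V^**\kappa$.
\end{proof}

\section{Proof of the pointwise form of Cheeger's conjecture}

Our perturbations will be built from the following field. Note that the null set may be dense, so the derivative of the field cannot in general be continuous everywhere.

\begin{proposition}\label{prop:W}
Let $N\subset\R^d$ be Lebesgue null, let $B\subset\R^d$ be a ball of radius $1$, and let $\delta>0$. Then there are maps $W\colon B\to\R^d$ and $P\colon B\to\Pcal$ such that
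\begin{enumerate}[(i)]
\item $W$ is differentiable at every $x\in B$, with $|W(x)|\le\delta$ and $\|DW(x)-P(x)\|\le\delta$;
\item at every $x\in N\cap B$ the map $P$ is continuous and $\tr P(x)\ge\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $B=B_1$.

\proofstep{Step 1. Construction.}
We will choose fields $V_1,V_2,\dots$ by means of Lemma~\ref{lem:A1}. They determine functions $a_j,\tau_j$ on $\R^d$ and numbers $\eps_j$ through $\tau_{-1}=\tau_0:=0$ and
\[
a_j:=\frac1d\Bigl(\frac12-\tau_{j-2}\Bigr)_+^2,\qquad
\tau_j:=\tau_{j-1}+a_j\diverg V_j,\qquad
\eps_j:=\frac{2^{-j}\delta}{1+\LIP(a_j)} .
\]
By induction, $a_j$ and $\tau_j$ are bounded $C^1$-functions with bounded gradients, $0\le a_j\le1$, and $\tau_j\ge\tau_{j-1}$.

The delay in the definition of $a_j$ ensures that $\eps_{j+1}$ depends only on $V_1,\dots,V_{j-1}$. This allows us to cover $N$ by compact sets that are small enough at each stage; a similar interlacing is used in~\cite{Bar88} to split a null set into two ``small'' sets. Take closed balls $C_1,C_2,\dots$ with $\sum_i\Lcal^d(C_i)<\beta(\eps_1)$ such that each point of $N$ lies in infinitely many of them, and set $n_0:=0$. Suppose that $V_1,\dots,V_{j-1}$ and $n_{j-1}$ have been chosen, with
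\[
\sum_{i>n_{j-1}}\Lcal^d(C_i)<\beta(\eps_j).
\]
Since $\eps_{j+1}$ is already determined, we can choose $n_j>n_{j-1}$ with $\sum_{i>n_j}\Lcal^d(C_i)<\beta(\eps_{j+1})$. We then let $V_j$ be the field given by Lemma~\ref{lem:A1} for $\eps_j$ and
\[
K_j:=\bigcup_{n_{j-1}<i\le n_j}C_i .
\]
We will show that the proposition holds with
\[
W:=\sum_{j\geq1}a_jV_j,\qquad P:=\sum_{j\geq1}a_jDV_j .
\]

\proofstep{Step 2. Properties of $P$.}
Let $\tau:=\lim_j\tau_j$. We claim that
\begin{equation}\label{eq:tail}
\tau-\tau_{j+1}\le2\bigl(\tfrac12-\tau_j\bigr)_+\qquad\text{on $\R^d$, for all $j\ge-1$.}
\end{equation}
Fix a point and let $b:=(\frac12-\tau_j)_+\le\frac12$ there. Consider the increments $\tau_i-\tau_{i-1}$ with $i\ge j+2$. Each of them is at most $b^2$. Those for which $\tau_i\le\frac12$ add up to at most $b$. At most two of the others are non-zero, because $\tau_i>\frac12$ implies $a_l=0$ for all $l\ge i+2$. So the total is at most $b+2b^2\le2b$, which proves~\eqref{eq:tail}.

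The case $j=-1$ gives $\tau\le1$. The terms of the series for $P$ are symmetric and positive semidefinite, and their traces add up to $\tau$. Hence the series converges everywhere, $\tr P=\tau$, and $P\in\Pcal$.

Let $x\in N$. If we had $\tau(x)<\frac12$, then each of the infinitely many $j$ with $x\in K_j$ would satisfy
\[
\tau_j(x)-\tau_{j-1}(x)\ge\frac1{2d}\Bigl(\frac12-\tau(x)\Bigr)^2>0,
\]
which is impossible. Thus $\tr P(x)\ge\frac12$. Furthermore, by~\eqref{eq:tail},
\[
\Bigl\|P-\sum_{i\le j+1}a_iDV_i\Bigr\|\le2\bigl(\tfrac12-\tau_j\bigr)_+ .
\]
The finite sum and the right-hand side are continuous functions, and the value of the latter at $x$ tends to $0$ as $j\to\infty$. So $P$ is continuous at $x$, and (ii) holds.

\proofstep{Step 3. Differentiability of $W$.}
Clearly $|W|\le\sum_j\eps_j\le\delta$. For every $x\in B_1$,
\[
(a_jV_j)^*(x)\le a_j(x)V_j^*(x)+\LIP(a_j)\|V_j\|_\infty
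\le2\bigl(\tau_j(x)-\tau_{j-1}(x)\bigr)+2^{-j}\delta .
\]
The right-hand side is summable in $j$. By dominated convergence for the difference quotients, $W$ is differentiable at $x$ and
\[
DW(x)=\sum_jD(a_jV_j)(x)=P(x)+\sum_jV_j(x)\otimes\nabla a_j(x).
\]
The last sum has norm at most $\sum_j\eps_j\LIP(a_j)\le\delta$.
\end{proof}

In the next two lemmas, $Y$ is a separable normed space with distance $\rho$, the map $\phi\colon Y\to\R^d$ is $1$-Lipschitz, and $S\subset Y$ is a non-empty set such that $\phi(S)$ is Lebesgue null. By the \emph{Euclidean case} we mean that $Y=\R^d$ and $\phi=\Id$. In expressions such as $\Lip(g-A(x)\phi)(x)$, the matrix $A(x)$ is held fixed.

\begin{lemma}\label{lem:perturb}
Let $M\colon Y\to\Bcal$ be continuous at every point of $S$, let $\theta\colon Y\to[0,\infty)$ be a continuous function that is positive on $S$, and let $\eps>0$. Then there are maps $g\colon Y\to\R^d$ and $P\colon Y\to\Pcal$ such that
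\begin{enumerate}[(i)]
\item $|g(x)|\le\theta(x)$ and $\Lip\bigl(g-M(x)P(x)\phi\bigr)(x)\le\eps$ for every $x\in Y$;
\item at every $x\in S$ the map $P$ is continuous and $\tr P(x)\ge\frac12$;
\item in the Euclidean case, $g$ is differentiable everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in S$ choose an open neighbourhood $U_z$ on which $\theta>0$ and $\|M-M(z)\|\le\eps/4$. Set
\[
\Omega:=\bigcup_{z\in S}U_z,\qquad
\theta':=\min\{\theta,\dist(\cdot,Y\setminus\Omega)^2\},
\]
where $\dist(\cdot,\emptyset):=\infty$. By separability, $\Omega$ is covered by countably many balls $B(x_i,r_i)$ with $r_i\le\frac13$ such that each $B(x_i,3r_i)$ lies in some $U_z$ and $\theta'\ge\theta'(x_i)/2>0$ on $B(x_i,3r_i)$.

Take Lipschitz functions $\psi_i\colon Y\to[0,1]$, smooth in the Euclidean case, that equal $1$ on $B(x_i,r_i)$ and vanish outside $B(x_i,2r_i)$. The Lipschitz functions $\chi_i:=\psi_i\prod_{j<i}(1-\psi_j)$ vanish outside $\Omega$ and form a locally finite partition of unity in $\Omega$. Choose numbers $\delta_i$ with
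\[
0<\delta_i\le\theta'(x_i)/2,\qquad\sum_i\bigl(1+\LIP(\chi_i)\bigr)\delta_i\le\eps/2 .
\]
Let $W_i,P_i$ be given by Proposition~\ref{prop:W} for the null set $\phi(S)$, the ball $B(\phi(x_i),1)$ and the number $\delta_i$. Then $W_i\circ\phi$ and $P_i\circ\phi$ are defined on $B(x_i,3r_i)$. Extending each term by zero, we set
\[
g:=\sum_i\chi_i\,M(x_i)\,(W_i\circ\phi),\qquad P:=\sum_i\chi_i\,(P_i\circ\phi).
\]
Then $|g|\le\theta'\le\theta$, the map $P$ takes values in $\Pcal$, and (ii) holds.

If $x\notin\Omega$, then $P(x)=0$ and $|g(y)|\le\rho(x,y)^2$ for all $y$. This gives (i) and (iii) at $x$.

Now let $x\in\Omega$. Only finitely many terms contribute near $x$, and we need only consider those with $x\in B(x_i,3r_i)$. In particular, (iii) holds at $x$. For each of these terms, as $y\to x$,
\begin{align*}
\chi_i(y)W_i(\phi(y))-\chi_i(x)W_i(\phi(x))
&=\chi_i(x)\,DW_i(\phi(x))\bigl(\phi(y)-\phi(x)\bigr)\\
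&\quad+\bigl(\chi_i(y)-\chi_i(x)\bigr)W_i(\phi(y))+o(\rho(x,y)).
\end{align*}
Since also $\|M(x_i)-M(x)\|\le\eps/2$, we conclude that
\[
\Lip\bigl(g-M(x)P(x)\phi\bigr)(x)
\le\sum_i\chi_i(x)\Bigl(\frac\eps2+\delta_i\Bigr)+\sum_i\LIP(\chi_i)\delta_i\le\eps .\qedhere
\]
\end{proof}

We now iterate this perturbation according to the rule of Lemma~\ref{lem:matrix}.

\begin{lemma}\label{lem:iterate}
Let $S\subset X\subset Y$ and $0<s<1$, and assume that $\sigma_{\phi|_X}>s$ on $S$. Then there is a $2$-Lipschitz map $f\colon Y\to\R^d$ with
\[
\defect_{\phi|_X}(f|_X,x)\ge\frac{s}{28d}\qquad\text{for every $x\in S$.}
\]
In the Euclidean case, if $S$ is a $G_\delta$-set, then $f$ can moreover be chosen to be differentiable at every point of $\R^d\setminus S$.
\end{lemma}

\begin{proof}
Let $\eta:=s/(56d)$ and fix open sets $O_k\supset S$, $k\ge0$. For the last assertion we choose them with $\bigcap_kO_k=S$; otherwise we take $O_k=Y$.

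We construct maps $f_k\colon Y\to\R^d$ and $A_k\colon Y\to\Bcal$, starting from $f_0:=0$ and $A_0:=0$, such that $A_k$ is continuous at every point of $S$ and
\begin{equation}\label{eq:ind}
\Lip\bigl(f_k-A_k(x)\phi\bigr)(x)\le(1-2^{-k})\eta\qquad\text{for every $x\in Y$.}
\end{equation}
Suppose that $f_k$ and $A_k$ are given.

\proofstep{Step 1. Points of $X$ that detect $A_k$.}
Let $z\in S$. For each $\lambda\in\mathbb S^{d-1}$ there are points $y\in X$ arbitrarily close to $z$ with $|\lambda\cdot(\phi(y)-\phi(z))|>s\rho(z,y)$, and this condition is open in $\lambda$. By the compactness of the sphere and by~\eqref{eq:ind}, there is a finite set $F_z\subset X\cap B(z,2^{-k})\setminus\{z\}$ such that, for $x=z$,
\begin{gather}
\min_{\lambda\in\mathbb S^{d-1}}\ \max_{y\in F_z}\
\bigl(|\lambda\cdot(\phi(y)-\phi(x))|-s\rho(x,y)\bigr)>0,\label{eq:span}\\
\bigl|f_k(y)-f_k(x)-A_k(x)(\phi(y)-\phi(x))\bigr|<\eta\rho(x,y)
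\quad\text{for all $y\in F_z$.}\label{eq:approx}
\end{gather}
All quantities in these inequalities are continuous in $x$ at $z$. So both hold for every $x$ in a ball $B(z,t_z)$, and we may require $0<2t_z\le\dist(z,F_z)$. Define
\[
r_k(x):=\sup_{z\in S}\bigl(t_z-\rho(x,z)\bigr)_+,\qquad x\in Y.
\]
This function is $1$-Lipschitz, bounded by $1$, and positive on $S$.

Given $x\in S$, pick $z\in S$ with $t_z-\rho(x,z)>r_k(x)/2$ and set $F_k(x):=F_z$. Then \eqref{eq:span} and~\eqref{eq:approx} hold at $x$. Every $y\in F_k(x)$ satisfies $\rho(x,y)\ge t_z>r_k(x)/2$, and therefore
\begin{equation}\label{eq:scale}
r_k(x)+r_k(y)\le5\rho(x,y),\qquad 0<\rho(x,y)\le2^{1-k}.
\end{equation}

\proofstep{Step 2. The next perturbation.}
Apply Lemma~\ref{lem:perturb} with $M(x):=M_{Q_k}(A_k(x))$, $\eps:=2^{-k-1}\eta$ and
\[
\theta:=2^{-k-1}\min_{0\le j\le k}\min\Bigl\{\frac\eta5\,r_j,\ \dist(\cdot,Y\setminus O_j)^2\Bigr\}.
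\]
Call the resulting maps $g_k$ and $P_k$, and set
\[
f_{k+1}:=f_k+g_k,\qquad A_{k+1}:=A_k+M_{Q_k}(A_k)P_k .
\]
By Lemma~\ref{lem:matrix}(i), $A_{k+1}$ takes values in $\Bcal$. It is continuous at every point of $S$, and~\eqref{eq:ind} holds for $k+1$. This completes the induction.

\proofstep{Step 3. The limit.}
By~\eqref{eq:ind} we have $\Lip f_k\le1+\eta\le2$ everywhere in the normed space $Y$, so $f_k$ is $2$-Lipschitz. By the choice of $\theta$, the maps $f_k$ converge uniformly to a $2$-Lipschitz map $f$, and
\begin{equation}\label{eq:close}
|f-f_k|\le\min\Bigl\{\frac\eta5\,r_k,\ \dist(\cdot,Y\setminus O_k)^2\Bigr\}\qquad\text{for all $k$.}
\end{equation}

Fix $x\in S$ and $A\in\R^{d\times d}$. From \eqref{eq:approx}, \eqref{eq:scale} and~\eqref{eq:close} we get
\[
\bigl|f(y)-f(x)-A_k(x)(\phi(y)-\phi(x))\bigr|\le2\eta\rho(x,y)\qquad\text{for all $y\in F_k(x)$.}
\]
By the singular value decomposition there is $\lambda_k\in\mathbb S^{d-1}$ with
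\[
|(A_k(x)-A)v|\ge\|A_k(x)-A\|\,|\lambda_k\cdot v|\qquad\text{for all $v\in\R^d$.}
\]
By~\eqref{eq:span} there is $y_k\in F_k(x)$ with $|\lambda_k\cdot(\phi(y_k)-\phi(x))|>s\rho(x,y_k)$. Hence
\[
\frac{|f(y_k)-f(x)-A(\phi(y_k)-\phi(x))|}{\rho(x,y_k)}\ge s\|A_k(x)-A\|-2\eta .
\]
The points $y_k$ lie in $X\setminus\{x\}$ and converge to $x$. Since $\tr P_k(x)\ge\frac12$ for all $k$, Lemma~\ref{lem:matrix}(ii) shows that the upper limit of the right-hand side is at least
\[
\frac{s}{14d}-2\eta=\frac{s}{28d}.
\]
This proves the first assertion.

Finally, consider the Euclidean case with $S=\bigcap_kO_k$, and let $x\notin S$. Choose $k$ with $x\notin O_k$. By Lemma~\ref{lem:perturb}(iii), $f_k$ is differentiable at $x$. By~\eqref{eq:close}, $|f(y)-f_k(y)|\le|y-x|^2$ for all $y$. So $f$ is differentiable at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S:=\{x\in\phi^{-1}(N):\sigma_\phi(x)>s\}$. We may assume that $S\ne\emptyset$, and then $s<1$. Take an isometric embedding $\iota\colon X\to\ell^\infty$. Since $\phi$ is $1$-Lipschitz, $x\mapsto(\phi(x),\iota(x))$ embeds $X$ isometrically into $\R^d\times\ell^\infty$, normed by $\max\{|v|,\|w\|_\infty\}$. We identify $X$ with its image and let $Y$ be its linear span. Then $Y$ is separable, and the projection to $\R^d$ is a $1$-Lipschitz extension of $\phi$ to $Y$. Lemma~\ref{lem:iterate} now provides the map $f$.

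For the last assertion take the components of the maps obtained for $s=1/n$, $n\geq1$. Let $x\in\phi^{-1}(N)$. If $\sigma_\phi(x)>1/n$ for some $n$, then a component of the $n$th map is not differentiable at $x$. If $\sigma_\phi(x)=0$, then no function is differentiable at $x$.
\end{proof}

\section{Proof of Zahorski's theorem in higher dimensions}

It remains to pass from $G_\delta$-sets to their countable unions. As in~\cite{Zah46}, we add up the corresponding maps with rapidly decreasing weights. This works because Lemma~\ref{lem:iterate} gives both a uniform defect on the set and differentiability outside it.

\begin{proof}[Proof of Theorem~\ref{thm:Zahorski}]
Let $f\colon\R^d\to\R^m$ be Lipschitz. Its set of differentiability points is $\{x:\defect(f,x)=0\}$, which equals
\[
\bigcap_{n\geq1}\ \bigcup_{k\geq1}\ \bigcup_{A\in\mathbb Q^{m\times d}}
\Bigl\{x:|f(x+z)-f(x)-Az|\le\frac{|z|}n\ \text{ whenever }|z|\le\frac1k\Bigr\}.
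\]
The sets in braces are closed. So the non-differentiability set is a $G_{\delta\sigma}$-set, and it is null by Rademacher's theorem.

For the converse we may assume that $E\neq\emptyset$ and, by appending zero components, that $m=d$. Write $E=\bigcup_{n\ge1}E_n$ with non-empty null $G_\delta$-sets $E_n$. Apply Lemma~\ref{lem:iterate} in the Euclidean case with $X=\R^d$, $S=E_n$ and $s=\frac12$. After subtracting constants we obtain $2$-Lipschitz maps $h_n\colon\R^d\to\R^d$ with $h_n(0)=0$ and
\[
\defect(h_n,x)\ge\frac1{56d}\quad\text{for $x\in E_n$,}\qquad
\defect(h_n,x)=0\quad\text{for $x\notin E_n$.}
\]
Let $t:=1/(200d)$ and $f:=\sum_{n\geq1}t^nh_n$, which is Lipschitz.

If $x\notin E$, then $\defect(f,x)\le2\sum_{j>n}t^j$ for every $n$, so $f$ is differentiable at $x$. If $x\in E$, let $n$ be the least index with $x\in E_n$. Then $h_1,\dots,h_{n-1}$ are differentiable at $x$, and
\[
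\defect(f,x)\ge\frac{t^n}{56d}-2\sum_{j>n}t^j
=t^n\Bigl(\frac1{56d}-\frac2{200d-1}\Bigr)>0 .
\]
Hence $E$ is exactly the non-differentiability set of $f$.
\end{proof}

\end{document}
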